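\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eaux}{\mathbb{E}_{\rm aux}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SBM}{\mathsf{SBM}}
\newcommand{\Cyc}{\mathsf{Cyc}}
\newcommand{\Corr}{\mathsf{Corr}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ER}{Erd\H{o}s--R\'{e}nyi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\Poi}{Poisson}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

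\title{What can be learned about communities without finding them?\\[2mm]
\large A sharp search-to-decision reduction for the sparse stochastic block model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sparse stochastic block model has a range of parameters in which the communities can be found by exhaustive search but, apparently, not efficiently. We prove that an efficient test learns nothing in this range beyond the numbers of short cycles. Consider any block model of constant degree whose communities all have the same expected degree. If polynomial-size circuits cannot weakly recover the communities, then at every strictly smaller signal strength they cannot tell the graph from an \ER\ graph with adjusted cycle counts. The proof is a reduction, and it uses neither the low-degree heuristic nor any other hardness assumption.

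It follows that counting the communities is no easier than finding them, up to an arbitrarily small change in the signal. For full-rank models, the computational thresholds for detection and recovery are equal, wherever they lie. Under the Kesten--Stigum conjecture for recovery, cycle counts are optimal among efficient tests, which answers a question of Mossel, Sly and Sohn.
\end{abstract}

\section{Introduction}

Given a random graph with planted communities, one may try to recover the communities, to detect that they are present, or to estimate a summary such as their number. In the sparse stochastic block model, the known efficient algorithms for all three tasks stop working at the \emph{Kesten--Stigum threshold}~\cite{DKMZ,AS}. Exhaustive search continues to work below this threshold when there are many communities~\cite{BMNN,AS}.

Rush, Skerman, Wein and Yang~\cite{RSWY} asked which features of the community structure remain accessible when recovery is hard. They showed, up to logarithmic factors, that low-degree polynomials cannot count communities below the low-degree recovery threshold. Evidence of this kind concerns one class of algorithms. It leaves open that some new algorithm could count communities that nobody can find. We show that this cannot happen in the sparse block model, because any such algorithm can be converted into one that finds them.

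\paragraph{A counting problem.}
Give each of $n$ vertices an independent label in $[M]$, equal to $c$ with probability $\pi_c$. For constants $d>0$ and $\lambda\in(0,1)$, join two vertices with probability
\begin{equation}\label{eq:example}
\frac dn\Big(1-\lambda+\frac{\lambda}{\pi_c}\Big)\ \text{ if both have label $c$},\qquad \frac dn(1-\lambda)\ \text{ otherwise}.
\end{equation}
This is the binary observation model of~\cite{RSWY} at constant degree, with every vertex in a community. The Kesten--Stigum threshold is $d\lambda^2=1$. Let $\PP$ and $\QQ$ be two such models with the same $d$ and $\lambda$, and with community structures $(M,\pi)$ and $(M',\pi')$.

\begin{theorem}[Informal]\label{thm:informal}
Suppose an efficient test distinguishes $\PP$ from $\QQ$ with vanishing error. Then for every $\lambda'\in(\lambda,1)$, an efficient algorithm weakly recovers the communities in one of the two models at signal strength $\lambda'$. If $M=M'$, any test with non-vanishing advantage suffices.
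\end{theorem}

A loss of a constant factor in the signal would make such a statement empty near the threshold, and a logarithmic loss would make it empty everywhere. Here the loss is arbitrarily small. We deduce the statement from a description of all efficient tests (Theorem~\ref{thm:main}): wherever recovery is hard, the block model looks like an \ER\ graph conditioned on its numbers of short cycles. This description has two further consequences.

\paragraph{Detection and recovery have the same threshold.}
The Kesten--Stigum conjecture of Decelle, Krzakala, Moore and Zdeborov\'a~\cite{DKMZ} is used in two forms, one asserting hardness of recovery and the other hardness of detection. We prove that the two computational thresholds are equal, without locating either (Theorem~\ref{thm:thresholds}). The two forms of the conjecture are therefore equivalent.

\paragraph{The best efficient test.}
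Mossel, Sly and Sohn~\cite{MSS} proved that cycle counts give the most powerful test when recovery is information-theoretically impossible. They asked whether, under a suitable complexity conjecture, cycle counts remain optimal among efficient tests up to the Kesten--Stigum threshold. We show that the recovery conjecture itself suffices (Theorem~\ref{thm:testing}).

\subsection{Related Work and Open Problems}

\paragraph{The low-degree framework.}
Low-degree lower bounds at the Kesten--Stigum threshold are known for detection~\cite{HS17,BBKMW} and for recovery~\cite{SW}. For counting communities, the work of~\cite{RSWY} was followed by~\cite{CGGV} and by the sharp low-degree thresholds of Skeja, Guti\'errez Espinoza, Skerman and Wein~\cite{SGSW}. Moitra and Wein~\cite{MW} derived the optimal efficient error rates in the spiked Wigner model from a strengthened low-degree conjecture. Passing from polynomials to general algorithms requires a conjecture of this type, and some general versions are false~\cite{BHJK}.

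\paragraph{Relations between testing and recovery.}
A recovery algorithm can be turned into a test by checking its output on held-out data. This direction is used in~\cite{RSWY,DHSS,Li}. For algorithms with unlimited running time, the opposite direction was proved in~\cite{MSS}, after earlier special cases including~\cite{MNS}. That proof works with the posterior distribution and a truncated second moment, and gives no information once recovery is statistically possible. Theorem~\ref{thm:main} is its computational counterpart.

Search-to-decision reductions are known for planted clique~\cite{HS24}, and for random local functions with a polynomial loss in the number of constraints~\cite{App,TV}. Nagda and Raghavendra~\cite{NR} determine the best efficient advantage for planted clique under the planted clique conjecture, and Nagda and Wein~\cite{NW} relate weak to strong testing in Gaussian models. We know of no published efficient reduction from recovery to testing in the constant-degree stochastic block model.

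\paragraph{Techniques.}
Our starting point is a next-bit hybrid argument in the style of Yao~\cite{Yao}. The main step is modeled on the cavity method, which El Alaoui, Krzakala and Jordan~\cite{EKJ} used to improve rough bounds on posterior overlaps to bounds of the optimal order. Revealing a few labels (``pinning'') is also a standard device~\cite{CKPZ}, as is validation on held-out edges~\cite{HS17,DHSS}. The new ingredient is a cavity step that acts on an arbitrary circuit and increases its size by only a constant factor, so that it can be repeated $O(\log n)$ times.

\paragraph{Open problems.}
We assume constant degree, a constant number of communities, and equal expected degrees. In particular we do not treat the regime of~\cite{RSWY,SGSW} in which the communities cover $o(n)$ vertices, where degrees are informative. An extension to that regime would be interesting. Our reduction is stated for circuits, and we have not attempted a uniform version. It also needs room to add a little noise, so it says nothing about tests for noiseless planted coloring.

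\section{Main results}

\subsection{Efficient testing and recovery}

An algorithm is \emph{efficient} if it is a family of randomized Boolean circuits of polynomial size. We identify a test $F$ with its acceptance probability $F(G)\in[0,1]$. It \emph{strongly distinguishes} $\PP$ and $\QQ$ if $|\E_\PP F-\E_\QQ F|\to1$.

\begin{definition}
Let the labels have prior $\pi$, and let $V_c$ be the set of vertices with label $c$. An algorithm achieves \emph{weak recovery} if, for some constant $\varepsilon>0$, with probability $1-o(1)$ it outputs a set $S\subseteq[n]$ with $\max_c\big||S\cap V_c|-\pi_c|S|\big|\ge\varepsilon n$.
\end{definition}

This is equivalent to the definition in~\cite{AS}. A task is \emph{easy} if an efficient algorithm performs it along some infinite sequence of sizes $n$, and \emph{hard} otherwise. Remark~\ref{rem:alln} treats algorithms that work for all $n$.

\subsection{Model formulation}

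\begin{definition}[Balanced block model]
Let $\pi$ be a probability vector on $[M]$ with positive entries. A \emph{kernel} is a symmetric $M\times M$ matrix $K$ with entries at least $-1$ and $\sum_b\pi_bK(c,b)=0$ for all $c$. Under $\SBM(d,K)$, the labels $\sigma_1,\dots,\sigma_n$ are i.i.d.\ with law $\pi$. Given the labels, each pair $ij$ is an edge independently with probability $\frac dn(1+K(\sigma_i,\sigma_j))$.
\end{definition}

The parameters $d,\pi,K$ do not depend on $n$, and we regard $\pi$ as part of the kernel. Norms, traces and eigenvalues of $K$ refer to the operator $(K\phi)(c)=\sum_b\pi_bK(c,b)\phi(b)$ on $L^2(\pi)$. Model~\eqref{eq:example} has $K(c,b)=\lambda(\one[c=b]/\pi_c-1)$, so $\tr K^\ell=(M-1)\lambda^\ell$.

\begin{definition}
Fix $d$. A kernel $K$ is \emph{inside the hard phase} if $K=tK_0$ for some $t\in(0,1)$ and some kernel $K_0$ such that weak recovery is hard in $\SBM(d,K_0)$.
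\end{definition}

Keeping each edge with probability $t$ and adding each pair with probability $(1-t)d/n$ maps $\SBM(d,K_0)$ to $\SBM(d,tK_0)$, up to $o(1)$ in total variation. Thus hardness at $K_0$ implies hardness at every $tK_0$. Abbe and Sandon~\cite{AS} proved that weak recovery is easy when $d\|K\|^2>1$. Consequently every $K$ inside the hard phase satisfies
\begin{equation}\label{eq:KS}
d\|K\|^2<1.
\end{equation}
The recovery conjecture, stated for circuits, gives the converse for all kernels with entries greater than $-1$.

\begin{definition}[Cycle model]
Put $\mu_\ell=d^\ell/(2\ell)$, and let $Z^K=(Z_\ell)_{\ell\ge3}$ have independent coordinates $Z_\ell\sim\Poi(\mu_\ell(1+\tr K^\ell))$. To sample $\Cyc_R(d,K)$, draw $Z^K$ and then draw $G(n,d/n)$ conditioned on having exactly $Z_\ell$ cycles of length $\ell$ for $3\le\ell\le R$. If no such graph exists, output the empty graph.
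\end{definition}

The cycle model has no communities, and it depends on $K$ only through its spectrum.

\begin{theorem}[Pseudorandomness]\label{thm:main}
Let $K$ be inside the hard phase. There are constants $C$ and $\vartheta<1$ such that for every efficient test $F$ and every $R\ge3$,
\[
\limsup_{n\to\infty}\big|\E_{\SBM(d,K)}F-\E_{\Cyc_R(d,K)}F\big|\le C\vartheta^R .
\]
\end{theorem}

\begin{theorem}[Planted versus planted]\label{thm:testing}
Let $K,K'$ be inside the hard phase, possibly with different priors and numbers of communities. Put $\PP=\SBM(d,K)$ and $\QQ=\SBM(d,K')$. The following two subsets of $[0,1]^2$ have the same closure:
\begin{itemize}
\item the limit points of $(\E_\PP F,\E_\QQ F)$, over efficient tests $F$;
\item the pairs $(\E\varphi(Z^K),\E\varphi(Z^{K'}))$, over measurable $\varphi$ with values in $[0,1]$.
\end{itemize}
Each such pair is approached by tests that use finitely many cycle counts. In particular,
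\[
\sup_{F\ {\rm efficient}}\ \limsup_{n\to\infty}|\E_\PP F-\E_\QQ F|=d_{\rm TV}(Z^K,Z^{K'})<1,
\]
and this number is $0$ if $K$ and $K'$ have the same nonzero eigenvalues, with multiplicity.
\end{theorem}

Theorem~\ref{thm:informal} is the contrapositive for model~\eqref{eq:example}, whose spectrum does not depend on $\pi$. The choice $K'=0$ gives the best efficient trade-off between the two errors when testing against $G(n,d/n)$.

\begin{theorem}[Equality of thresholds]\label{thm:thresholds}
Fix $d$ and a kernel $K$ of rank $M-1$. Let $t_{\rm rec}$ be the infimum of those $t\in(0,1]$ for which weak recovery in $\SBM(d,tK)$ is easy. Define $t_{\rm det}$ in the same way for strongly distinguishing $\SBM(d,tK)$ from $G(n,d/n)$, with $\inf\varnothing=1$ in both cases. Then $t_{\rm det}=t_{\rm rec}$.
\end{theorem}

\subsection{Proof overview}\label{sec:overview}

Fix $K=tK_0$ inside the hard phase. Write
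\[
W=1+K,\qquad w=1-t,\qquad \Lambda=1+\max_{c,b}|K(c,b)|,\qquad \delta_\ell=\tr K^\ell ,
\]
so that $w\le W\le\Lambda$ entrywise. The letter $C$ denotes constants depending only on $d,K_0,t$.

For $\tau\in(0,d]$, let $\PP_\tau$ be the model in which, given the labels, the pairs $ij$ receive independent $\Poi(\tau W(\sigma_i,\sigma_j)/n)$ numbers of edges. All functions of the graph see only the underlying simple graph. The edge probabilities of $\PP_d$ and $\SBM(d,K)$ are of order $1/n$ and differ by $O(n^{-2})$, so these models are within $o(1)$ in total variation. For $x,y\in\RR^n$ put $\langle x,y\rangle=\frac1n\sum_ix_iy_i$ and $|x|^2=\langle x,x\rangle$. Let $k_c$ be the vector $(K(c,\sigma_i))_{i\in[n]}$.

\paragraph{Rare success implies recovery.}
The first step strengthens the hardness assumption: a circuit cannot correlate with the labels even with inverse polynomial probability. It is proved in Section~\ref{sec:reduction}.

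\begin{proposition}[No leakage]\label{prop:leak}
For all $\varepsilon,A>0$ and all sufficiently large $n$, the following holds. For every $\tau\in(0,d]$ and every deterministic circuit of size at most $n^A$ that outputs a set $S=S(G)$,
\[
\PP_\tau\Big(\max_c|\langle\one_S,k_c\rangle|>\varepsilon\Big)\le n^{-A}.
\]
\end{proposition}

\paragraph{Main quantity to bound: the prediction of the next edge.}
If edges arrive one at a time, a test yields a predictor for the location of the next edge. Its correlation with the truth is only of order $n^{-1/2}$. Short paths already achieve this order, since two vertices at distance $\ell$ are joined at a rate modified by the factor $1+\delta_{\ell+1}$. We must show that nothing else does. For fixed $R$ and $i\neq j$, let
\[
\kappa_{ij}(G)=\begin{cases}\delta_{\ell+1}&\text{if }\dist_G(i,j)=\ell<R,\\0&\text{otherwise.}\end{cases}
\]
A real function of the graph has \emph{cost} at most $s$ if it equals $\sum_{m\le s}\alpha_mF_m$, where the $F_m$ are deterministic $\{0,1\}$-valued circuits of size at most $s$ and $\sum_m|\alpha_m|\le s$.

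\begin{proposition}[Next-edge bound]\label{prop:pair}
There are $C$ and $\vartheta<1$ such that the following holds for all fixed $A$ and $R\ge3$. Let $X_{ij}$, $i<j$, have cost at most $n^A$, and put $\cE_\tau(X)=\frac1n\sum_{i<j}\E_{\PP_\tau}X_{ij}^2$. Then, uniformly in $X$ and $\tau\in(0,d]$,
\[
\Big|\frac1n\sum_{i<j}\E_{\PP_\tau}\big[X_{ij}\,(K(\sigma_i,\sigma_j)-\kappa_{ij})\big]\Big|\le(C\vartheta^R+o(1))\sqrt{\cE_\tau(X)}+o(1).
\]
\end{proposition}

\paragraph{The cavity step.}
A statistic can learn about $\sigma_i$ only through the neighbors of $i$. We delete $i$ and measure how the statistic responds when $i$ is attached to a vertex $a$. The response predicts $\sigma_a$. After scaling, it has the same inner product with the truth, while its squared norm has shrunk by a factor of about $d\|K\|^2$. The other neighbors of $i$ must be averaged out under a law that depends on their labels. We do this by sampling, which reveals $O(1)$ labels on average. After $O(\log n)$ steps the norm is negligible. The cost is still polynomial, and the revealed labels have only polynomially many possible values, so Proposition~\ref{prop:leak} applies at every step.

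\paragraph{Putting it all together.}
In Section~\ref{sec:proofs} we compare the block model with the process that adds edges at rates $(1+\kappa_{ij})/n$. Proposition~\ref{prop:pair} shows that efficient tests barely distinguish them. A likelihood ratio computation then identifies the output of this process with the cycle model.

\section{A cavity method for efficient statistics}\label{sec:cavity}

In this section we deduce Proposition~\ref{prop:pair} from Proposition~\ref{prop:leak}. The symbol $\E$ denotes expectation under $\PP_\tau$.

\subsection{From sets to vectors}

\begin{lemma}\label{lem:vector}
There is a sequence $A_n\to\infty$ such that for large $n$, every $\tau\in(0,d]$, and every $x(G)\in\RR^n$ whose coordinates have cost at most $n^{A_n}$,
\[
\PP_\tau\Big(\max_c|\langle x,k_c\rangle|>|x|/A_n\Big)\le n^{-A_n}.
\]
\end{lemma}

\begin{proof}
It suffices to prove this for each constant $A$ in place of $A_n$. Consider the $2n$ sets $\{j:x_j\ge x_i\}$ and $\{j:x_j\le x_i\}$. Membership in each is a linear threshold function of polynomially many circuit outputs. Every linear threshold function of $s$ bits can be written with integer weights of $O(s\log s)$ bits~\cite{Mur}, so these sets have circuits of polynomial size. Fix $\varepsilon>0$. By Proposition~\ref{prop:leak}, with probability at least $1-n^{-A}$ each of them satisfies $\max_c|\langle\one_S,k_c\rangle|\le\varepsilon$.

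On this event, if $x\neq0$, rescale so that $|x|=1$ and write $x=\int_0^\infty(\one_{x>z}-\one_{x<-z})\,dz$. At most a fraction $z^{-2}$ of the coordinates exceed $z$ in absolute value. Hence $|\langle x,k_c\rangle|\le2\varepsilon z_0+\Lambda/z_0$ for every $z_0>0$. Take $z_0=2\Lambda A$ and $\varepsilon=1/(4Az_0)$.
\end{proof}

We also allow functions that depend on the labels $\sigma_U$ of a fixed set $U$ of \emph{pinned} vertices. Their cost is the maximum cost over the values of $\sigma_U$. Below, ``polynomial cost'' and ``$|U|=O(\log n)$'' refer to bounds $n^A$ and $A\log n$ with $A$ fixed. We write $\negl$ for $n^{-\omega(1)}$, and ``w.o.p.'' for ``with probability $1-\negl$''. The terms $o(1)$ and $\negl$ may depend on $A$, $R$ and the model parameters, but are uniform in everything else, including $\tau$.

By a union bound over the $M^{|U|}$ values of $\sigma_U$, Lemma~\ref{lem:vector} gives
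\begin{equation}\label{eq:NL}
\max_c|\langle x,k_c\rangle|\le o(1)\,|x|\quad\text{w.o.p.,}
\end{equation}
simultaneously for polynomially many vectors $x(G,\sigma_U)$ of polynomial cost. All quantities to which we apply this are polynomially bounded, so the exceptional event contributes $\negl$ to their expectations. A vector indexed by a subset of $[n]$ is extended by zeros.

\subsection{Removing one vertex}

Fix $i\in V\subseteq[n]$, put $V'=V\setminus\{i\}$, and let $U\subseteq V'$ have size $O(\log n)$. Let $\cH$ be the $\sigma$-field generated by $G[V']$ and $\sigma_{V'}$. It is independent of $\sigma_i$.

Let $h$ be a function of $(G[V],\sigma_U)$. For a multiset $\xi$ of vertices in $V'$, write $h(\xi)$ for the value of $h$ when $G[V']$ is kept and $i$ is joined to exactly the vertices of $\xi$. Put $D_ah(\xi)=h(\xi+a)-h(\xi)$. For any function $g$ of $\xi$, define
\[
|g|_r^2=n^{-r}\sum_{a_1,\dots,a_r\in V'}g(a_1+\dots+a_r)^2,\qquad \cQ(g)=\sum_{r\ge0}\frac{(\tau w/2)^r}{r!}\,|g|_r^2 .
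\]
For $c\in[M]$ and $u\in[0,1]$, let $T_{c,u}g$ be the mean of $g(\xi)$ when the multiplicities $\xi_a$ are independent Poisson variables with means $\frac\tau n(1+uK(c,\sigma_a))$. Explicitly,
\begin{equation}\label{eq:T}
T_{c,u}g=e^{-m-uz_c}\sum_{r\ge0}\frac{\tau^r}{r!}\,n^{-r}\sum_{a_1,\dots,a_r\in V'}g(a_1+\dots+a_r)\prod_{p=1}^r\big(1+uK(c,\sigma_{a_p})\big),
\end{equation}
where $m=\tau|V'|/n$ and $z_c=\tau\langle\one_{V'},k_c\rangle$. Thus $T_{c,1}h=\E[h\mid\cH,\sigma_i=c]$, while $T_0:=T_{c,0}$ does not depend on $c$. Since the labels are independent, $\E z_c^2\le C/n$ and $z_c=o(1)$ w.o.p. Also $|z_c|\le d\Lambda$ always.

\begin{lemma}\label{lem:vertex}
If $h$ has polynomial cost, then for all $c$ and $u$,
\begin{align}
\E\Big[\cQ(h)+\frac\tau n\sum_{a\in V'}\cQ(D_ah)\Big]&\le C\,\E h^2,\label{eq:crude}\\
\E\Big[\big((T_{c,u}-T_0)h\big)^2+\frac\tau n\sum_{a\in V'}\big((T_{c,u}-T_0)D_ah\big)^2\Big]&\le o(1)\,\E h^2+\negl,\label{eq:blind}\\
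\E\Big[\frac\tau n\sum_{a\in V'}(T_{c,u}D_ah)^2\Big]&\le(1+o(1))\,\E h^2+\negl.\label{eq:bessel}
\end{align}
\end{lemma}

\begin{proof}
Applying~\eqref{eq:T} to $h^2$ with $u=1$ and using $W\ge w$ gives $\sum_r\frac{(\tau w)^r}{r!}|h|_r^2\le C\,\E[h^2\mid\cH]$. Moreover,
\[
\frac1n\sum_a|D_ah|_r^2\le2|h|_{r+1}^2+2|h|_r^2\qquad\text{and}\qquad \tau\,\frac{(\tau w/2)^r}{r!}\le\frac1w\cdot\frac{(\tau w)^{r+1}}{(r+1)!}.
\]
This proves~\eqref{eq:crude}.

For~\eqref{eq:blind}, let $g$ be $h$ or one of the $D_ah$, and fix $r_0$. For $r\le r_0$, freeze all but one argument of $g(a_1+\dots+a_r)$. This produces polynomially many vectors of polynomial cost, and w.o.p.\ all of them satisfy~\eqref{eq:NL}. Expand
\[
\prod_{p=1}^r(1+uK(c,\sigma_{a_p}))-1=\sum_{p=1}^ruK(c,\sigma_{a_p})\prod_{p'<p}(1+uK(c,\sigma_{a_{p'}})),
\]
and in the $p$-th term sum over $a_p$ first. Together with $z_c=o(1)$, this shows that the $r$-th term of $(T_{c,u}-T_0)g$ has absolute value at most $\epsilon_r\frac{\tau^r}{r!}|g|_r$, where $\epsilon_r=o(1)$ for $r\le r_0$. For larger $r$ the same bound holds with $\epsilon_r=C\Lambda^r$. By Cauchy--Schwarz, w.o.p.
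\[
\big((T_{c,u}-T_0)g\big)^2\le\cQ(g)\sum_{r\ge0}\epsilon_r^2\,\frac{(2d/w)^r}{r!}.
\]
The last sum is $o(1)$ if $r_0\to\infty$ slowly enough. Now~\eqref{eq:blind} follows from~\eqref{eq:crude}.

For~\eqref{eq:bessel}, put $\nu_a=\frac\tau nW(c,\sigma_a)$. Under the law defining $T_{c,1}$, the variables $(\xi_a-\nu_a)/\sqrt{\nu_a}$ are orthonormal, and their inner products with $h$ are $\sqrt{\nu_a}\,T_{c,1}D_ah$. Bessel's inequality, averaged over $c$, gives
\[
\frac\tau n\sum_a\sum_c\pi_cW(c,\sigma_a)\,(T_{c,1}D_ah)^2\le\E[h^2\mid\cH].
\]
Take expectations, and use~\eqref{eq:blind} and the triangle inequality to replace $T_{c,1}$ by $T_0$. Since $\sum_c\pi_cW(c,\sigma_a)=1$, we obtain~\eqref{eq:bessel} for $u=0$. A second use of~\eqref{eq:blind} gives it for all $c,u$.
\end{proof}

The leading constant $1$ in~\eqref{eq:bessel} is what lets the reduction work up to the threshold.

\subsection{Contraction of pair statistics}

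Fix an eigenfunction $\psi$ of $K$ of unit norm and with nonzero eigenvalue. The vector $(\psi(\sigma_j))_j$ is a fixed linear combination of the $k_c$, so~\eqref{eq:NL} also holds with this vector in place of $k_c$.

For $U\subseteq V\subseteq[n]$, a \emph{pair statistic} on $(V,U)$ is a family $f(i,j,c)$ of functions of $(G[V],\sigma_U)$, indexed by $i,j\in V$ and $c\in[M]$, with $\sum_c\pi_cf(i,j,c)=0$ identically. Its cost is the largest cost of an entry. It is \emph{$\rho$-far} if, for every graph, $f(i,j,\cdot)=0$ whenever $\dist_{G[V]}(i,j)\le\rho$. Define
\[
\|f\|^2=\frac1{n^2}\sum_{i,j,c}\pi_c\,\E f(i,j,c)^2,\qquad \Corr(f)=\frac1{n^2}\sum_{i,j}\E\big[f(i,j,\sigma_i)\,\psi(\sigma_j)\big].
\]
Clearly $|\Corr(f)|\le C\|f\|$. The next construction uses auxiliary randomness that is independent of $(\sigma,G)$. We write $\Eaux$ for expectation over it.

\begin{lemma}[Cavity step]\label{lem:step}
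There are $C$ and $\vartheta<1$ with the following property. Let $0\le\rho\le R$, and let $f$ be a $\rho$-far pair statistic on $(V,U)$ of polynomial cost $s$, with $|U|=O(\log n)$. Then there is a random $\max(\rho-1,0)$-far pair statistic $f^+$, on a random pair $(V^+,U^+)$, such that:
\begin{enumerate}
\item[(i)] $f^+$ has cost at most $C(s+n^3)$, and $|U^+|-|U|$ is stochastically dominated by $\Poi(C)$;
\item[(ii)] $\Eaux\|f^+\|^2\le\vartheta^2\|f\|^2+\negl$;
\item[(iii)] $\big|\Corr(f)-\Eaux\Corr(f^+)\big|\le\big(C\,\one[\rho=0]+o(1)\sqrt{|U|+1}\big)\,n^{-1/2}\|f\|+\negl$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Construction.} Choose $i$ uniformly from $[n]$. If $i\notin V\setminus U$, keep $(V,U)$ and set $f^\circ=f^+=0$. Otherwise use the notation of the previous subsection, with $V^+=V'$ and $h_{j,c}=f(i,j,c)$.

Put $B=2\Lambda^2/w$, and let $L$ be a constant chosen below. Independently for $l=1,\dots,L$, draw $u_l$ uniformly from $[0,1]$ and a multiset $\xi_l$ with independent $\Poi(B\tau/n)$ multiplicities on $V'$. Let $U^+$ consist of $U$ and all vertices of the $\xi_l$. Define
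\[
\omega_c(u,\xi)=e^{(B-1)m}\prod_{a\in\xi}\frac{1+uK(c,\sigma_a)}B ,
\]
where the product respects multiplicity. For $a,j\in V'$, set
\[
g(a,j,c)=\frac1L\sum_{l=1}^L\omega_c(u_l,\xi_l)\,D_ah_{j,c}(\xi_l),\qquad
f^\circ(a,j,b)=\tau\sum_c\pi_cK(b,c)\,g(a,j,c).
\]
Finally, $f^+$ is obtained from $f^\circ$ by setting to zero the entries with $\dist_{G[V']}(a,j)\le\max(\rho-1,0)$.

The weights $\omega_c(u_l,\xi_l)$ lie in $[0,e^{Bd}]$ and are determined by $\sigma_{U^+}$. Hence each entry of $f^\circ$ is a combination, with bounded coefficients, of $2LM$ entries of $f$ in which the edges at $i$ have been fixed. Also $\sum_b\pi_bf^\circ(a,j,b)=0$, and the distance condition has a circuit of size at most $n^3$. This proves~(i).

\medskip\noindent\emph{Norm.} Fix $i\in V\setminus U$. Let $\xi$ have the law of $\xi_l$. Comparing with~\eqref{eq:T}, for any function $p$ of $\xi$ we have
\begin{equation}\label{eq:IS}
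\E_\xi[\omega_c(u,\xi)p(\xi)]=e^{uz_c}\,T_{c,u}p,\qquad \E_\xi[\omega_c(u,\xi)^2p(\xi)^2]\le C\cQ(p).
\end{equation}
The second bound uses $B\tau(\Lambda/B)^2=\tau w/2$. Thus, over the auxiliary randomness, $g(a,j,c)$ has mean $\int_0^1e^{uz_c}T_{c,u}D_ah_{j,c}\,du$ and variance at most $C\cQ(D_ah_{j,c})/L$. By~\eqref{eq:bessel}, \eqref{eq:crude} and $z_c=o(1)$ w.o.p.,
\[
\Eaux\,\E\Big[\frac\tau n\sum_ag(a,j,c)^2\Big]\le\big(1+C_0/L+o(1)\big)\,\E h_{j,c}^2+\negl,
\]
where $C_0$ does not depend on $L$. Next, $\sum_b\pi_bf^\circ(a,j,b)^2\le\tau^2\|K\|^2\sum_c\pi_cg(a,j,c)^2$. Summing over $a,j$ and averaging over $i$ gives
\begin{equation}\label{eq:fcirc}
\Eaux\|f^\circ\|^2\le d\|K\|^2\big(1+C_0/L+o(1)\big)\|f\|^2+\negl.
\end{equation}
By~\eqref{eq:KS} we can choose $L$ and $\vartheta$ with $d\|K\|^2(1+C_0/L)<\vartheta^2<1$. Since $\|f^+\|\le\|f^\circ\|$, this proves~(ii).

\medskip\noindent\emph{Pinned rows.} For $i\in U$, apply~\eqref{eq:NL} to the vectors $f(i,\cdot,c)$. These rows contribute to $\Corr(f)$ at most
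\[
\frac{o(1)}n\sum_{i\in U}\sum_c\E\,|f(i,\cdot,c)|+\negl\le o(1)\sqrt{|U|/n}\,\|f\|+\negl .
\]

\noindent\emph{Other rows.} Fix $i\in V\setminus U$. The entry $j=i$ vanishes. For $j\in V'$, the variable $\psi(\sigma_j)$ is $\cH$-measurable and $\sum_c\pi_cT_0h_{j,c}=0$. Differentiating the Poisson means with respect to $u$ gives
\[
\E[f(i,j,\sigma_i)\mid\cH]=\sum_c\pi_c(T_{c,1}-T_0)h_{j,c}=\sum_c\pi_c\int_0^1\frac\tau n\sum_aK(c,\sigma_a)\,T_{c,u}D_ah_{j,c}\,du .
\]
Put
\[
Y_c(u,\xi)=\omega_c(u,\xi)\,\frac{\tau}{n^2}\sum_{a,j\in V'}K(c,\sigma_a)\psi(\sigma_j)\,D_ah_{j,c}(\xi).
\]
By~\eqref{eq:IS},
\[
\frac1n\sum_j\E[f(i,j,\sigma_i)\psi(\sigma_j)]=\sum_c\pi_c\,\E_{u,\xi}\,\E\big[e^{-uz_c}Y_c(u,\xi)\big].
\]
The conditional mean of $\Corr(f^\circ)$ given $i$ is the same expression without the factor $e^{-uz_c}$. For each fixed $\xi$, apply~\eqref{eq:NL} to the vectors $j\mapsto D_ah_{j,c}(\xi)$. With~\eqref{eq:IS} and~\eqref{eq:crude}, this yields
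\[
\E_{u,\xi}\,\E\,Y_c^2\le\frac{o(1)}n\sum_j\E h_{j,c}^2+\negl .
\]
Since $\E(e^{-uz_c}-1)^2\le C/n$, Cauchy--Schwarz shows that dropping the factor costs $o(n^{-1/2})\|f\|+\negl$ on average over $i$.

\medskip\noindent\emph{Discarded entries.} It remains to compare $f^\circ$ with $f^+$. If $\rho=0$, they differ in at most $n$ pairs, namely $a=j$. By Cauchy--Schwarz, $|\Corr(f^\circ-f^+)|\le Cn^{-1/2}\|f^\circ\|$, and we apply~\eqref{eq:fcirc}.

If $\rho\ge1$ and $\dist_{G[V']}(a,j)\le\rho-1$, then $h_{j,c}(\xi+a)=0$ because $f$ is $\rho$-far. Therefore
\[
|f^\circ(a,j,b)|\le\beta_j:=\frac CL\sum_{c,l}\omega_c(u_l,\xi_l)\,|h_{j,c}(\xi_l)|.
\]
Given $i$, we have $\Eaux\E\beta_j^2\le C\sum_c\E h_{j,c}^2$ by~\eqref{eq:IS} and~\eqref{eq:crude}. The number of vertices within distance $R$ of $j$ has second moment $O_R(1)$, by comparison with a $\Poi(d\Lambda)$ branching process. By Cauchy--Schwarz, the discarded entries contribute $O_R(\|f\|/n)$. This completes~(iii).
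\end{proof}

\subsection{Proof of Proposition~\ref{prop:pair}}

Set $X_{ij}=0$ for $i\ge j$. We split the sum according to the distance between $i$ and $j$.

\medskip\noindent\emph{Distance at least $R$.} Here $\kappa_{ij}=0$. By the spectral decomposition of $K$, it suffices to bound $n\,\Corr(f_0)$ for
\[
f_0(i,j,c)=X_{ij}\,\one[\dist_G(i,j)\ge R]\,\psi(c),
\]
where $\psi$ ranges over an orthonormal family of eigenfunctions with nonzero eigenvalues. Such $\psi$ have mean zero. Thus $f_0$ is an $(R-1)$-far pair statistic on $([n],\varnothing)$, and $\|f_0\|^2\le\cE_\tau(X)/n$.

Apply Lemma~\ref{lem:step} for $J=\lceil\log n/\log(1/\vartheta)\rceil$ rounds, obtaining $f_k$ with pinned sets $U_k$. By~(i), every $f_k$ has cost at most $n^{A'}$ for a constant $A'$, and $|U_k|$ is dominated by $\Poi(Ck)$. Choose a constant $A''$ such that $\Poi(CJ)$ exceeds $A''\log n$ with probability at most $n^{-A'-3}$. If $|U_k|$ exceeds $A''\log n$, stop and replace $f_k$ and all later statistics by zero. This keeps the hypotheses of the lemma valid and changes the expected correlation by $O(n^{-3})$ in total.

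By~(ii), $\Eaux\|f_k\|^2\le\vartheta^{2k}\|f_0\|^2+\negl$. In particular $\Eaux|\Corr(f_J)|\le C\|f_0\|/n+\negl$. Summing~(iii) and using Cauchy--Schwarz,
\begin{align*}
|\Corr(f_0)|&\le\frac{\|f_0\|}{\sqrt n}\sum_{k<J}\vartheta^k\Big(C\,\one[k\ge R-1]+o(1)\sqrt{Ck+1}\Big)+\frac{C\|f_0\|}n+O(n^{-3})\\
&\le(C\vartheta^R+o(1))\frac{\sqrt{\cE_\tau(X)}}n+O(n^{-3}).
\end{align*}

\noindent\emph{Distance $\ell<R$.} Let $v=(v_0,\dots,v_\ell)$ be distinct vertices, let $h(G)$ have polynomial cost, and let $\Psi$ be a fixed function on $[M]^{\ell+1}$ with mean zero under $\pi^{\otimes(\ell+1)}$. We claim that
\begin{equation}\label{eq:finite}
|\E[h\,\Psi(\sigma_v)]|\le o(1)\sqrt{\E h^2}+\negl .
\end{equation}
Indeed, write $\Psi=\sum_p\Psi_p$, where $\Psi_p$ has mean zero in its $p$-th argument for all values of the others. Remove the vertex $v_p$. Then $|\E[h\Psi_p(\sigma_v)\mid\cH]|$ is at most a constant times $\sum_c|(T_{c,1}-T_0)h|$, and~\eqref{eq:blind} gives the claim.

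We use
\[
\Psi(c_0,\dots,c_\ell)=\big(K(c_0,c_\ell)-\delta_{\ell+1}\big)\prod_{p<\ell}W(c_p,c_{p+1}),
\]
whose mean is $\tr(W^\ell K)-\delta_{\ell+1}=0$. Let $I_v$ indicate that $v$ is the lexicographically first shortest path from $v_0$ to $v_\ell$. Let $h_v(G)$ be the value of $I_vX_{v_0v_\ell}$ on the graph $G$ with the edges of the path $v$ added. Given $\sigma$, the path is present with probability $(1+O(1/n))(\tau/n)^\ell\prod_pW(\sigma_{v_p},\sigma_{v_{p+1}})$, independently of $h_v$. Hence~\eqref{eq:finite} gives
\[
\big|\E\big[I_vX_{v_0v_\ell}\big(K(\sigma_{v_0},\sigma_{v_\ell})-\delta_{\ell+1}\big)\big]\big|\le o(1)\,(\tau/n)^\ell\sqrt{\E h_v^2}+\negl .
\]
The same independence gives $(\tau/n)^\ell\,\E h_v^2\le2w^{-\ell}\,\E[I_vX_{v_0v_\ell}^2]$. There are at most $n^{\ell+1}$ tuples $v$, and each ordered pair at distance $\ell$ is selected by exactly one of them. By Cauchy--Schwarz, these pairs contribute at most
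\[
\frac{o(1)}n\,(n\tau^\ell)^{1/2}\big(2w^{-\ell}\,n\,\cE_\tau(X)\big)^{1/2}+\negl=o(1)\sqrt{\cE_\tau(X)}+\negl .
\]
Summing over $\ell<R$ completes the proof.\qed

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:testing} and~\ref{thm:thresholds}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider two graph processes that start from the empty graph. In $(G_\tau)$, given $\sigma$, each non-edge $ij$ appears at rate $W(\sigma_i,\sigma_j)/n$, so $G_\tau\sim\PP_\tau$. In the Markov process $(\widetilde G_\tau)$, it appears at rate $(1+\kappa_{ij}(\widetilde G_\tau))/n$. The kernel of $W^\ell$ is an average of entries of $W$, and $1+\delta_\ell=\tr W^\ell$. Thus $w\le1+\kappa_{ij}\le\Lambda$.

\medskip\noindent\emph{Comparison of the processes.} Define
\[
\Phi_\tau(G)=\E[F(\widetilde G_d)\mid\widetilde G_\tau=G],\qquad \nabla_{ij}\Phi(G)=\Phi(G\cup\{ij\})-\Phi(G).
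\]
The process $\widetilde G$ can be run by proposing each pair at rate $\Lambda/n$ and accepting with probability $(1+\kappa_{ij})/\Lambda$. Fix the proposals, the uniform variables used to accept them, and the coins of $F$. If there are at most $n^2$ proposals, which fails with exponentially small probability, the final output is a polynomial-size circuit in $G$. By Hoeffding's inequality and a union bound over all graphs, some average of polynomially many such circuits is uniformly within $n^{-3}$ of $\Phi_\tau$. Proposition~\ref{prop:pair} therefore applies to $\nabla\Phi_\tau$ and $\nabla(\Phi_\tau^2)$, since the approximation changes both of its sides by $o(1)$.

The backward equation is $\partial_\tau\Phi_\tau=-\frac1n\sum_{i<j}(1+\kappa_{ij})\nabla_{ij}\Phi_\tau$. Writing $\Delta_{ij}=K(\sigma_i,\sigma_j)-\kappa_{ij}$ and evaluating all functions at $G_\tau$, we obtain
\begin{align*}
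\frac d{d\tau}\E\Phi_\tau&=\frac1n\sum_{i<j}\E[\Delta_{ij}\nabla_{ij}\Phi_\tau],\\
\frac d{d\tau}\E\Phi_\tau^2&=\frac1n\sum_{i<j}\E\big[(1+\kappa_{ij})(\nabla_{ij}\Phi_\tau)^2\big]+\frac1n\sum_{i<j}\E\big[\Delta_{ij}\nabla_{ij}(\Phi_\tau^2)\big].
\end{align*}
Put $I=\int_0^d\cE_\tau(\nabla\Phi_\tau)\,d\tau$ and $\epsilon=C\vartheta^R+o(1)$. Since $0\le\Phi_\tau\le1$, we have $|\nabla_{ij}(\Phi_\tau^2)|\le2|\nabla_{ij}\Phi_\tau|$. Integrating the second identity gives $1\ge wI-2\epsilon\sqrt{dI}-o(1)$, so $I\le C$. Integrating the first gives
\begin{equation}\label{eq:hybrid}
|\E F(G_d)-\E F(\widetilde G_d)|\le\epsilon\sqrt{dI}+o(1)\le C\vartheta^R+o(1).
\end{equation}

\noindent\emph{The law of $\widetilde G_d$.} Let $(G^0_\tau)$ be the process in which each non-edge appears at rate $1/n$. The likelihood ratio of the trajectory of $\widetilde G$ with respect to that of $G^0$ is
\[
\mathcal L_n=\prod_{\text{arrivals }(\tau,ij)}\big(1+\kappa_{ij}(G^0_{\tau-})\big)\cdot\exp\Big(-\int_0^d\frac1n\sum_{i<j:\ ij\notin G^0_\tau}\kappa_{ij}(G^0_\tau)\,d\tau\Big).
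\]
Let $\Gamma=(\Gamma_3,\dots,\Gamma_R)$ be the cycle counts of $G^0_d$. We use three standard facts about sparse \ER\ graphs (see~\cite{JLR}). The $\Gamma_\ell$ converge to independent $\Poi(\mu_\ell)$ variables. With high probability the cycles of length at most $R$ are disjoint. The number of pairs at distance $\ell-1$ in $G^0_\tau$, divided by $n$, has bounded mean and converges in $L^1$ to $\tau^{\ell-1}/2$.

When the short cycles are disjoint, the product in $\mathcal L_n$ has one factor $1+\delta_\ell$ for the last edge of each $\ell$-cycle with $\ell\le R$, and all other factors are $1$. The integral converges in probability to $\sum_{\ell=3}^R\mu_\ell\delta_\ell$. Hence $\mathcal L_n-\mathcal L(\Gamma)\to0$ in probability, where
\[
\mathcal L(z)=\prod_{\ell=3}^R(1+\delta_\ell)^{z_\ell}e^{-\mu_\ell\delta_\ell}.
\]
This is the likelihood ratio of $\bigotimes_\ell\Poi(\mu_\ell(1+\delta_\ell))$ with respect to $\bigotimes_\ell\Poi(\mu_\ell)$. Thus $\mathcal L_n$ and its limit in law both have mean one, and $\mathcal L_n$ is uniformly integrable. Restricting first to finitely many values $z$, we conclude that
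\[
\E F(\widetilde G_d)=\E[\mathcal L_nF(G^0_d)]=\sum_z\Pr\big((Z_3,\dots,Z_R)=z\big)\,\E[F(G^0_d)\mid\Gamma=z]+o(1),
\]
where the sum is over attainable $z$. The law of $G^0_d$ is within $o(1)$ of $G(n,d/n)$, so the right side is $\E_{\Cyc_R(d,K)}F+o(1)$. Together with~\eqref{eq:hybrid}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:testing}]
The two cycle models arise by applying one and the same random map to $Z^K$ and to $Z^{K'}$. So the expectations of any test under them form a pair of the second kind. Theorem~\ref{thm:main}, with $R\to\infty$, gives one inclusion.

Conversely, any $\varphi$ can be approximated in $L^1$, under both laws, by a function of finitely many coordinates that is constant outside a finite set. Applying such a function to the cycle counts is an efficient test. By Theorem~\ref{thm:main} with $R\to\infty$, its expectations converge to those under $Z^K$ and $Z^{K'}$.

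Finally, the Hellinger affinity of $Z^K$ and $Z^{K'}$ is
\[
\exp\Big(-\frac12\sum_{\ell\ge3}\mu_\ell\big(\sqrt{1+\tr K^\ell}-\sqrt{1+\tr K'^\ell}\big)^2\Big).
\]
It is positive by~\eqref{eq:KS}, since $|\sqrt{1+\tr K^\ell}-1|\le M\|K\|^\ell$ and likewise for $K'$. Hence the total variation distance is less than $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thresholds}]
If $t<t_{\rm rec}$, then $tK$ is inside the hard phase. So is the zero kernel, for which recovery is impossible. By Theorem~\ref{thm:testing}, detection at $t$ is hard. Hence $t_{\rm det}\ge t_{\rm rec}$.

If $t_{\rm rec}<t\le1$, recovery is easy at $\gamma t$ for some $\gamma\in(0,1)$. Split the input into $G_1$ and $G_2$ as in Lemma~\ref{lem:score} below. Add each pair to $G_1$ with probability $(1-\gamma)d/n$, run the recovery algorithm, and compute the score of its output $S$. Under $G(n,d/n)$, the score is $o(1)$ with high probability. Under $\SBM(d,tK)$,
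\[
y_S(c)=\frac tn\sum_bK(c,b)\big(|S\cap V_b|-\pi_b|S|\big).
\]
The null space of the matrix $K$ is spanned by $\pi$, so this matrix is injective on vectors whose entries sum to zero. Weak recovery therefore bounds $\|y_S\|_\infty$, and hence the score, away from zero. Thresholding the score gives a strong test, so $t_{\rm det}\le t_{\rm rec}$.
\end{proof}

\begin{lemma}[Validation]\label{lem:score}
Let $G\sim\SBM(d,K_0)$ on $N$ vertices, for any kernel $K_0$, and fix $\gamma\in(0,1)$. Put each edge in $G_1$ with probability $\gamma$ and in $G_2$ otherwise. With $d_2=(1-\gamma)d$, define
\begin{gather*}
\score(S)=\frac{\#\{v:\ v\text{ has no $G_2$-neighbor in }S\}}N-e^{-d_2|S|/N},\\
y_S(c)=\frac1N\sum_{i\in S}K_0(c,\sigma_i).
\end{gather*}
There are constants $c_1,c_2>0$ such that, for any list of polynomially many sets computed from $G_1$ and independent randomness, with high probability every $S$ in the list satisfies
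\[
c_1\|y_S\|_\infty^2-o(1)\le\score(S)\le c_2\|y_S\|_\infty^2+o(1).
\]
\end{lemma}

\begin{proof}
Condition on $\sigma$, $G_1$ and the list. We may assume that $G_1$ has $O(N)$ edges and that the label frequencies are $\pi+o(1)$. The non-edges $ij$ of $G_1$ lie in $G_2$ independently, with probabilities $\frac{d_2}N(1+K_0(\sigma_i,\sigma_j))+O(N^{-2})$. Thus the conditional mean of $\score(S)$ is
\[
e^{-d_2|S|/N}\Big(\sum_c\pi_ce^{-d_2y_S(c)}-1\Big)+o(1).
\]
Since $y_S$ is bounded and $\sum_c\pi_cy_S(c)=0$, the main term lies between two positive constant multiples of $\|y_S\|_\infty^2$. The count in the score is a sum of $N$ indicators, and each independent edge affects at most two of them. The tail bound for read-two families~\cite{GLSS} says that such a sum deviates from its mean by $\epsilon N$ with probability at most $2e^{-\epsilon^2N}$. Take $\epsilon=N^{-1/4}$ and a union bound.
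\end{proof}

\section{Reduction from weak recovery to rare success}\label{sec:reduction}

It remains to prove Proposition~\ref{prop:leak}. Suppose that it fails for some $\varepsilon,A$ and infinitely many $n$. For each such $n$, fix a degree $\tau$ and a circuit $S(\cdot)$ that violate it. Say that the circuit \emph{succeeds} when $\max_c|\langle\one_S,k_c\rangle|>\varepsilon$. We construct a weak recovery algorithm for $\SBM(d,K_0)$, contradicting hardness.

\paragraph{High-level description of the proof.}
The circuit might succeed only on unusual community sizes, or only on unusual graphs. Passing to a random subset of the vertices lets us reach the former with inverse polynomial probability. Resampling a small fraction of the edges lets us reach the latter. Held-out edges then identify a good output among polynomially many attempts.

\paragraph{Algorithm definition.}
Put $\gamma=t^{1/3}$, and let $N$ be any integer with $|\gamma N-n|\le1$. The input is $G\sim\SBM(d,K_0)$ on $N$ vertices. The constants $A_1,A_2$ are chosen below.
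\begin{enumerate}
\item Split $G$ into $G_1$ and $G_2$ as in Lemma~\ref{lem:score}.
\item Draw $n^{A_1}$ independent uniform injections $\iota:[n]\to[N]$. For each one, let $H_\iota$ be the graph on $[n]$ obtained by pulling back $G_1$.
\item For each $\iota$, repeat the following $n^{A_2}$ times. Form $G'$ by keeping each edge of $H_\iota$ with probability $\gamma\tau/d$, and then adding each pair with probability $(1-t)\tau/n$. Append $\iota(S(G'))$ to a list.
\item Output a set of maximum score in the list.
\end{enumerate}
This has polynomial-size circuits, with all real constants rounded to sufficient precision.

We use the reverse hypercontractive inequality of Mossel, Oleszkiewicz and Sen~\cite{MOS}. Let $\nu$ be a product measure on a finite product space, and let $\mathcal T$ be the operator that resamples each coordinate independently with probability $\eta$. If $q<p<1$ and $1-\eta\le(1-p)/(1-q)$, then $\|\mathcal Th\|_q\ge\|h\|_p$ for all positive $h$. Taking $p=-q=\eta/2$ and letting $h$ decrease to the indicator of an event $E$ with $\nu(E)>0$ gives
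\begin{equation}\label{eq:RH}
\E_\nu\big[(\mathcal T\one_E)^{-\eta/2}\big]\le1/\nu(E).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:leak}]
\emph{Part 1: some injection has good labels.} Call $\sigma'\in[M]^n$ \emph{good} if the circuit succeeds with probability at least $n^{-A}/2$ under $\PP_\tau$ given the labels $\sigma'$, and the label counts of $\sigma'$ are within $A_0\sqrt{n\log n}$ of $n\pi$. For a large constant $A_0$, Hoeffding's inequality shows that the good labelings have $\pi^{\otimes n}$-measure at least $n^{-A}/4$.

Condition on the input labels $\sigma$. With high probability their count vector $m$ is within $\sqrt{N\log N}$ of $N\pi$. Let $\mathrm{Mult}_k$ be the law of the counts of $k$ independent samples from $\pi$. A good $\sigma'$ with count vector $m'$ satisfies
\[
\Pr(\sigma\circ\iota=\sigma')=\pi^{\otimes n}(\sigma')\,\frac{\mathrm{Mult}_{N-n}(m-m')}{\mathrm{Mult}_N(m)}\ge\pi^{\otimes n}(\sigma')\,n^{-O(1)}.
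\]
The inequality is Stirling's formula, since $N-n=\Theta(n)$ and $m-m'$ is within $O(\sqrt{n\log n})$ of $(N-n)\pi$. Hence, for large $A_1$, with high probability some injection makes $\sigma\circ\iota$ good. Fix the first such $\iota$. Given $\sigma$, this choice is independent of the edges.

\medskip\noindent\emph{Part 2: some resampling succeeds.} Given $\sigma$ and $\iota$, the graph $G'$ has a product law $\nu$, with edge probabilities
\[
\Big(\frac{\gamma^2\tau}N(1+K_0)+\frac{(1-t)\tau}n\Big)\big(1+O(1/n)\big)=\frac\tau n\,W\,\big(1+O(1/n)\big).
\]
Here the kernels are evaluated at the labels of the endpoints. The law $\nu_0$ of the simple graph under $\PP_\tau$, given the labels $\sigma\circ\iota$, has edge probabilities of the same form. Therefore $\chi^2(\nu_0\|\nu)=O(1/n)$. If $E$ is the set of graphs on which the circuit succeeds for these labels, Cauchy--Schwarz gives $\nu(E)\ge\nu_0(E)^2/2\ge n^{-2A}/8$.

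Whatever the state of a pair $e$ in $H_\iota$, it is present in $G'$ with probability at least $(1-t)\tau/n$ and absent with probability at least $(1-\gamma)/2$. So its transition kernel dominates $\eta\nu_e$, for a constant $\eta\in(0,1)$ that does not depend on $\tau$. We can thus generate $G'$ from $H_\iota$ in two stages. First draw a graph $H'$ using the residual kernels, and then apply the resampling $\mathcal T$. The marginal law of $H'$ is $\nu$, because that of $G'$ is. By Jensen's inequality and~\eqref{eq:RH},
\[
\E\big[\Pr(G'\in E\mid H_\iota)^{-\eta/2}\big]\le8n^{2A}.
\]
For large $A_2$, Markov's inequality gives $\Pr(G'\in E\mid H_\iota)\ge n^{1-A_2}$ with high probability. One of the $n^{A_2}$ trials then succeeds with high probability. The list thus contains a set $S$ with $\|y_S\|_\infty\ge\gamma\varepsilon/2$.

\medskip\noindent\emph{Part 3: selection.} By Lemma~\ref{lem:score}, with high probability the output $\widehat S$ has $\|y_{\widehat S}\|_\infty$ bounded below by a positive constant. Since
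\[
y_{\widehat S}(c)=\frac1N\sum_bK_0(c,b)\big(|\widehat S\cap V_b|-\pi_b|\widehat S|\big),
\]
the algorithm achieves weak recovery for infinitely many $N$. This is the required contradiction.
\end{proof}

\begin{remark}\label{rem:alln}
A test that works for all large $n$ gives a recovery algorithm that works for all large $n$. Precisely, let $K=tK_0$ satisfy~\eqref{eq:KS}, and suppose that an efficient test violates the bound of Theorem~\ref{thm:main} even with $\liminf$ in place of $\limsup$. Let $B_k$ be the set of $n$ at which the conclusion of Proposition~\ref{prop:leak} fails for $(\varepsilon,A)=(1/k,k)$. If no $B_k$ were cofinite, we could choose increasing $n_k\notin B_k$, and the proposition would hold along $(n_k)$. The proof of Theorem~\ref{thm:main} at size $n$ uses the proposition only at size $n$, so the bound would hold along $(n_k)$, a contradiction. Hence some $B_k$ is cofinite, and the algorithm above works for all large $N$.
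\end{remark}

\end{document}
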